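\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cnd}{Cap-SNDP}
\newcommand{\Route}{\textnormal{\textsc{Route}}}
\newcommand{\ind}{\hspace*{15pt}}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title{Sublinear Approximation for Capacitated Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Capacitated Survivable Network Design problem a planner buys edges, each with a cost and a capacity, so that every pair of vertices gets a prescribed connectivity.
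The problem has been studied for thirty years, yet no approximation ratio sublinear in the number $n$ of vertices was known, even for a single pair.
For every fixed $\epsilon>0$ we give a deterministic $O(n^{1/2+\epsilon}\sqrt{\log 2R})$-approximation algorithm for arbitrary pairwise requirements, where $R$ is the largest requirement.
Our starting point is the connectivity threshold argument that Chestnut and Zenklusen used for Network Flow Interdiction.
The same ratio holds for directed Fixed-Charge Flow, which improves the ratio for Minimum Shared Edges from $O(n^{3/4})$ to $O(n^{1/2+\epsilon})$.
\end{abstract}

\smallskip
\noindent{\small{\bf Keywords:} Capacitated network design, fixed-charge flow, approximation algorithms, Gomory-Hu trees}

\section{Introduction}

A planner has to build a network inside an undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges.
Edge $e$ can be bought once, at cost $c(e)$, and then provides capacity $u(e)$.
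Each pair of vertices $i,j$ has a requirement $r_{ij}$, and $R$ denotes the largest of them.
The \emph{Capacitated Survivable Network Design problem (\cnd{})} asks for a cheapest set $F\subseteq E$ such that, for all $i$ and $j$, every $i$-$j$-cut in $(V,F)$ has capacity at least $r_{ij}$.

With unit capacities this is Survivable Network Design, for which Jain~\cite{jain} gave a $2$-approximation.
General capacities model equipment that comes in different sizes, and they make the problem much harder.
The case of one pair is already the classical Fixed-Charge Flow problem.
It is as hard to approximate as Label Cover, both in directed graphs~\cite{eks,cckk} and in undirected graphs~\cite{ckln}.

The known algorithms are far from these lower bounds.
Goemans et al.~\cite{ggpstw} gave an $O(\min\{m,R\})$-approximation in 1994.
Carr et al.~\cite{cflp} used knapsack-cover inequalities to obtain a ratio of one plus the size of a largest bond in the underlying simple graph, which can be $\Theta(n^2)$.
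Chakrabarty et al.~\cite{cckk} showed that this relaxation has integrality gap $\Omega(n)$ for a single pair.
They asked for the approximability of \cnd{}, and noted that they had no non-trivial algorithm even when all capacities are $1$ or $U$.
Logarithmic or polylogarithmic ratios are known in special cases, such as equal requirements for all pairs~\cite{cckk,bcks}, or a single sink to which the bought edges must be connected~\cite{hkkn}.
A ratio of $O(n)$ follows easily from Jain's description of basic solutions (see Section~\ref{sec:algorithm}), and we regard it as the bound to beat.

We give an $O(n^{1/2+\epsilon}\sqrt{\log 2R})$-approximation algorithm for \cnd{}, with no restriction on the costs or on the pairs that have requirements.
For polynomially bounded capacities the ratio is $O(n^{1/2+\epsilon})$.
To our knowledge this is the first ratio sublinear in $n$, even for one pair.
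It remains sublinear for requirements up to $2^{n^{1-\delta}}$, for any fixed $\delta>0$.
For requirements around $2^n$ and beyond we only obtain $O(n)$.

The idea behind the algorithm comes from the opposite problem of attacking a network.
The $2(n-1)$-approximation of Chestnut and Zenklusen~\cite{cz} for Network Flow Interdiction guesses a split of the edges into those measured by cost and those measured by capacity.
It merges the pairs of vertices whose connectivity in the second class exceeds a threshold, and solves an easy problem on what remains.
The error is the threshold times a number of \emph{vertex pairs}, which a Gomory-Hu tree keeps below $n$.
We use the same scheme to build a network.
An optimal solution contains few expensive edges, so only the few pairs of their endpoints contribute to the error.
Pairs above the threshold behave like single arcs, and a shortest path through such arcs increases the flow.

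Two more steps are needed.
To reach the exponent $1/2$ we apply the threshold argument recursively, in the spirit of the recursive greedy method~\cite{charikar}, and control congestion with exponential lengths as in~\cite{gk}.
To handle many pairs we show that the nearly tight cuts around a suitable vertex are the nearly minimum cuts of \emph{one} flow network, although they belong to different pairs with different requirements.
A Gomory-Hu tree locates the suitable vertices.
We then grow balls around them until two balls meet, as is common for Steiner problems~\cite{akr}.

Section~\ref{sec:prelim} fixes notation and defines a relaxed problem.
Section~\ref{sec:routing} develops the threshold argument for one flow, and Section~\ref{sec:pairs} reduces many pairs to single flows.
The algorithm is assembled in Section~\ref{sec:algorithm}, and Section~\ref{sec:variants} treats two directed variants.

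\section{Preliminaries}\label{sec:prelim}

Capacities in a \cnd{} instance are positive integers, requirements are nonnegative integers, and costs are nonnegative rationals.
We assume that $E$ is feasible and $R\geq1$.
Parallel edges are allowed.
We assume $m\leq n^{O(1)}$; otherwise our ratios are multiplied by $(\log m)^{O(1/\epsilon)}$.
For $X\subseteq V$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $r(X)=\max\{r_{ij}\mid i\in X,\ j\notin X\}$, with $r(\emptyset)=r(V)=0$.
For a vector $x$ and a set $A$ we write $x(A)=\sum_{e\in A}x(e)$.

A set function $f$ is \emph{weakly supermodular} if all $X,Y\subseteq V$ satisfy at least one of
\[
f(X)+f(Y)\leq f(X\cap Y)+f(X\cup Y),\qquad f(X)+f(Y)\leq f(X\setminus Y)+f(Y\setminus X).
\]
The function $r$ is weakly supermodular for any choice of requirements~\cite{frank,ggpstw}.
For $z\in\R^E_{\geq0}$ the cut function $z(\delta(X))$ satisfies both inequalities in reverse.
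Hence the \emph{deficiency} $h_z(X)=r(X)-z(\delta(X))$ is weakly supermodular.
The next fact is due to Jain~\cite{jain} for $u=1$, and we recall his argument.

\begin{fact}\label{fact:jain}
Let $f$ be weakly supermodular and let $x$ be a vertex of $\{x\mid 0\leq x\leq u,\ x(\delta(X))\geq f(X)\text{ for all }X\}$.
Then fewer than $2n$ edges have $0<x(e)<u(e)$.
\end{fact}
\begin{proof}
Let $F$ be the set of these edges and let $\chi_X\in\R^F$ be the incidence vector of $\delta(X)\cap F$.
The vectors of the tight sets span $\R^F$.
If $X$ and $Y$ are tight, then one of the pairs $X\cap Y,X\cup Y$ and $X\setminus Y,Y\setminus X$ is tight, with equality in the corresponding cut inequality.
Since $x>0$ on $F$, the vectors of this pair sum to $\chi_X+\chi_Y$.

Take a maximal laminar family $\mathcal L$ of nonempty tight sets.
Say that two sets overlap if they intersect and neither contains the other.
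Suppose that a tight set $X$ lies outside the span of $\mathcal L$, and choose $X$ to overlap the fewest members of $\mathcal L$.
It overlaps some $Y\in\mathcal L$, and one set of the pair above is outside the span.
That set does not overlap $Y$, and by laminarity it overlaps only members that $X$ overlaps, a contradiction.
So $|F|\leq|\mathcal L|<2n$.
\end{proof}

Most of our work concerns a relaxation in which cheap edges can be bought fractionally.
In a \emph{mixed instance} each edge is either a \emph{rented edge}, with a unit price $\ell(e)\in[0,1]$, or a \emph{toll edge}, with $\ell(e)=0$.
A \emph{reservation} is a vector $0\leq z\leq u$ with $z(e)\in\{0,u(e)\}$ on toll edges.
Its \emph{price} is $\ell\cdot z$ plus the number of toll edges in its support, and it is \emph{feasible} if $h_z\leq0$.

A \emph{toll network} is a digraph with positive capacities $u$ and nonnegative lengths $\ell$, some of whose arcs are toll arcs.
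For a flow $f$, let $\cost_\ell(f)$ be $\ell\cdot f$ plus the number of toll arcs in its support.
This cost is monotone and subadditive.
Flows need not respect the capacities; those that do are called feasible.

Let $z$ be a reservation and let $N$ be a capacitated digraph on a superset of $V$.
We write $N(X)$ for the capacity of the arcs that leave $X$.
The toll network $N^+$ contains the arcs of $N$, free of charge.
For each edge with $z(e)<u(e)$ it also contains two opposite arcs of capacity $u(e)-z(e)$ and length $\ell(e)$, which are toll arcs if $e$ is a toll edge.
To \emph{pay for} a feasible flow $f$ in $N^+$, we raise $z$ on each rented edge by the flow on its two new arcs, up to $u(e)$, and we buy the toll edges whose new arcs are used.
The price grows by at most $\cost_\ell(f)$.
If $f$ is a $p$-$v$-flow of value $\theta$, then the new reservation $z'$ satisfies
\begin{equation}\label{eq:pay}
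N(X)+(z'-z)(\delta(X))\geq\theta\qquad\text{for all $X\subseteq V$ with $p\in X$ and $v\notin X$.}
\end{equation}

\section{Routing with few tolls}\label{sec:routing}

We first describe the threshold argument in its simplest form.
Suppose that all lengths are zero and that an unknown feasible $p$-$t$-flow of value $D$ uses $K$ toll arcs.
Call a pair $(x,y)$ strong if $\theta$ units can be sent from $x$ to $y$ without toll arcs.
Decompose the flow into paths, split the paths at the ends of the toll arcs, and group the toll-free pieces by their ends.
There are $O(K^2)$ groups.
For a suitable $\theta=\Theta(D/K^2)$, the groups and toll arcs that carry less than $\theta$ carry less than $D$ in total.
So some path uses only strong pairs and toll arcs of capacity at least $\theta$.
A shortest path computation, with strong pairs as free arcs, then finds a flow of value $\theta$ with at most $K$ tolls.

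At this rate it takes $O(K^3)$ tolls to route $D/2$ units.
The waste comes from buying a long path again for every thin piece on it.
We reduce the total to about $K^{2+1/L}$, for any fixed integer $L\geq1$, by building strong pairs out of strong pairs in $L$ levels.

The procedure is Algorithm~\ref{alg:route}.
It works in a toll network with at most $M\geq2$ vertices and at most $M$ arcs, and it has two parameters, a power of two $\theta_{\min}$ and a number $W$.
At level $i$ it may exceed the capacities by a factor $\gamma_i$, where
\[
\gamma_0=1,\qquad \gamma_i=\gamma_{i-1}\lceil\log_2M\rceil+3\cdot8^i .
\]
The base case $\Route_0(x,y,\theta,\ell)$ returns a cheapest feasible $x$-$y$-flow of value $\theta$ that either avoids all toll arcs or consists of one toll arc.
A call that returns nothing has infinite cost.

\begin{algorithm}[ht]
{\bf Input:} vertices $x,y$, a power of two $\theta\geq\theta_{\min}$, lengths $\ell$.\\
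{\bf Output:} an $x$-$y$-flow $f\leq\gamma_iu$ of value $\theta$, or nothing.
\begin{enumerate}[{\bf 1}]\itemsep=-2pt
\item For each power of two $\beta$ with $1\leq\beta\leq2(\ell\cdot u+2W)$, start with $f=0$.
\item\ind While the value of $f$ is less than $\theta$
\item\ind\ind Let $w(e)$ be proportional to $2^{\lfloor f(e)/(\gamma_{i-1}u(e))\rfloor}$, with $\sum_ew(e)=1$.
\item\ind\ind Let $\ell'(e)=\ell(e)+\beta w(e)/u(e)$.
\item\ind\ind For each power of two $\theta'\in[\theta_{\min},\theta]$, find a cheapest $x$-$y$-path in the complete digraph in which $(v,v')$ costs $\cost_{\ell'}(\Route_{i-1}(v,v',\theta',\ell'))$.
\item\ind\ind Choose $\theta'$ to minimize the cost of its path divided by $\theta'$. If this is infinite, abandon $\beta$.
\item\ind\ind Add to $f$ an $x$-$y$-flow $f'$ of value $\theta'$ that is at most the coordinatewise maximum of the flows on the path.
\item\ind Reduce $f$ to a flow of value $\theta$, and store it if $f\leq\gamma_iu$.
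\item Return the stored flow that minimizes $\cost_\ell$.
\end{enumerate}
\caption{The procedure $\Route_i(x,y,\theta,\ell)$ for $i\geq1$.}\label{alg:route}
\end{algorithm}

The flow $f'$ in Line~7 exists because every $x$-$y$-cut is left by some pair on the path, and the flow of that pair sends at least $\theta'$ across it.
Moreover $f'\leq\gamma_{i-1}u$, and $\cost_{\ell'}(f')$ is at most the cost of the path.

The analysis compares the algorithm with the following structure.
A \emph{hierarchy of degree $d$} consists of weighted simple paths whose weighted sum $g$ is at most $u$, and vertex sets $H_0\supseteq H_1\supseteq\dots\supseteq H_L=\emptyset$.
Splitting the paths at their inner vertices in $H_i$ gives the \emph{pieces} of level $i$.
We require that a piece of level $0$ is a single toll arc or has no toll arc, and that a piece of level $i\geq1$ consists of at most $d$ pieces of level $i-1$.
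A \emph{link} of level $i$ is the class of all pieces of level $i$ with a given start and end, except that at level $0$ each toll arc forms a link of its own.
Let $n_i$ be the number of links of level $i$, and let $g_\lambda$ be the total weight of the pieces in a link $\lambda$.

To each link $\lambda$ we assign a unit flow $\phi_\lambda$ between its ends and an overhead $\omega_\lambda$.
At level $0$, $\phi_\lambda$ is the weighted average of its pieces and $\omega_\lambda=0$.
At level $i\geq1$, draw a piece of $\lambda$ with probability proportional to its weight, let $\lambda_1,\lambda_2,\dots$ be the links of the pieces it consists of, and put
\[
\phi_\lambda=\E\sum_j\phi_{\lambda_j},\qquad
\omega_\lambda=\E\sum_j\Bigl(\omega_{\lambda_j}+\frac{d^i}{g_{\lambda_j}}\Bigr).
\]
By induction, summing over the links of level $i$ gives
\begin{equation}\label{eq:sums}
\sum_\lambda g_\lambda\phi_\lambda=g\leq u,\qquad
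\sum_\lambda g_\lambda\omega_\lambda=\sum_{j=1}^{i}d^jn_{j-1}.
\end{equation}

\begin{lemma}\label{lem:route}
Consider a hierarchy of degree $d$ in which every link has weight at least $\theta_{\min}$ and $\sum_{j=1}^Ld^jn_{j-1}\leq W$.
Let $\lambda$ be a link of level $i$ from $x$ to $y$, and let $\theta\in[\theta_{\min},g_\lambda]$ be a power of two.
Then, for all lengths $\ell\geq0$, $\Route_i(x,y,\theta,\ell)$ returns a flow with $\cost_\ell$ at most $8^iZ$, where
$Z=\theta(\ell\cdot\phi_\lambda+\omega_\lambda)+d^i$.
\end{lemma}
\begin{proof}
For $i=0$ the flow $\theta\phi_\lambda$ is a candidate.
Let $i\geq1$.
By \eqref{eq:sums} we have $1\leq Z\leq\ell\cdot u+2W$, so the algorithm tries some $\beta\in[Z,2Z]$.
Consider one iteration for this $\beta$.
Since $\theta\phi_\lambda\leq u$, we have $\ell'\cdot\phi_\lambda\leq\ell\cdot\phi_\lambda+\beta/\theta$.

Take a piece of $\lambda$, with links $\lambda_1,\lambda_2,\dots$ at level $i-1$.
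Let $\theta'$ be the largest power of two that is at most $\theta$ and at most every $g_{\lambda_j}$.
Then $\theta'\geq\theta_{\min}$ and $1/\theta'\leq1/\theta+\sum_j2/g_{\lambda_j}$.
By induction, the ends of these links form a path whose cost divided by $\theta'$ is at most
\[
8^{i-1}\Bigl(\sum_j(\ell'\cdot\phi_{\lambda_j}+\omega_{\lambda_j})+\frac{d^i}{\theta'}\Bigr)
\leq8^{i-1}\Bigl(\sum_j\Bigl(\ell'\cdot\phi_{\lambda_j}+\omega_{\lambda_j}+\frac{2d^i}{g_{\lambda_j}}\Bigr)+\frac{d^i}{\theta}\Bigr).
\]
Averaging over the pieces shows that the ratio chosen in Line~6 is at most
\[
8^{i-1}\bigl(\ell'\cdot\phi_\lambda+2\omega_\lambda+d^i/\theta\bigr)\leq8^{i-1}(2Z+\beta)/\theta\leq8^iZ/(2\theta).
\]
The values $\theta'$ of all iterations sum to less than $2\theta$.
Hence the costs $\cost_{\ell'}(f')$ sum to at most $8^iZ$, and this also bounds $\cost_\ell(f)$.

It remains to show that $f$ is stored.
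Write $\gamma=\gamma_{i-1}$ and $\Phi=\sum_e2^{f(e)/(\gamma u(e))}$.
The term of $e$ is at most $2w(e)\Phi$.
Since $f'\leq\gamma u$ and $2^\xi\leq1+\xi$ on $[0,1]$, an iteration multiplies $\Phi$ by at most
\[
1+\frac2\gamma\sum_e\frac{w(e)f'(e)}{u(e)}\leq\exp\Bigl(\frac{2\cost_{\ell'}(f')}{\gamma\beta}\Bigr).
\]
So at the end $\Phi\leq M\exp(2\cdot8^i/\gamma)$, which gives $f(e)/u(e)\leq\gamma\log_2M+3\cdot8^i\leq\gamma_i$.
\end{proof}

We need the outcome in a local form.
With a budget of about $\kappa$ tolls, one can reach either the sink or more than $\kappa$ endpoints of the unknown toll arcs.

\begin{lemma}\label{lem:ball}
For fixed $L$ there are a number $\Lambda=O(\log^LM)$ and a polynomial time algorithm with the following properties.
The input is a toll network as above, a vertex $p$, a rational $D>0$, and integers $1\leq K\leq M$ and $0\leq\kappa\leq2K$.
The output is a vertex set $S\ni p$ and, for each $v\in S\setminus\{p\}$, a feasible $p$-$v$-flow of value $D/(K\Lambda)$ and cost at most $\Lambda(\kappa+1)^{1+1/L}$.
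If a feasible $p$-$t$-flow has value $D$ and cost at most $K$, and $T$ is the set of ends of its toll arcs, then
\[
t\in S\qquad\text{or}\qquad|S\cap T|>\kappa .
\]
The same holds for any larger $\Lambda$.
\end{lemma}
\begin{proof}
Put $b=\lceil(\kappa+1)^{1/L}\rceil$, $d=b\lceil1+2\ln M\rceil$, and $W=4LKbd^L$.
Let $\theta$ and $\theta_{\min}$ be the largest powers of two that are at most $D/(12K)$ and $D/(48LK^2)$, respectively.
The set $S$ consists of $p$ and all $v$ for which $\Route_L(p,v,\theta,\ell)$ has cost at most $8^LW/K$.
This bound is $O((\kappa+1)^{1+1/L}\log^LM)$.
We scale the flows down to value $D/(K\Lambda)$, which makes them feasible if $\Lambda\geq24\gamma_L$.

The while loop has $O(K)$ iterations, so each call makes polynomially many calls one level down.
All flows inside the recursion can be chosen as integer multiples of a common unit that divides $\theta_{\min}$ and the capacities.
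The encoding of the lengths grows polynomially from one level to the next.
As $L$ is fixed, the running time is polynomial.

Now suppose that $t\notin S$ and $|S\cap T|\leq\kappa$.
Decompose the given flow into at most $M$ simple paths, discarding cycles, and stop each path at its first vertex in $(T\cup\{t\})\setminus S$.
Put $H_0=S\cap T$.
Every toll arc on a stopped path is then a piece of level $0$.

Given $H_{i-1}$, call $d$ consecutive inner $H_{i-1}$-vertices of a path a window.
There are at most $M^2$ windows, and we let $H_i\subseteq H_{i-1}$ be a greedy hitting set for them.
If $|H_{i-1}|<d$, then $H_i=\emptyset$.
Otherwise each greedy choice hits at least a $d/|H_{i-1}|$ fraction of the remaining windows, so $|H_i|\leq(1+2\ln M)|H_{i-1}|/d\leq|H_{i-1}|/b$.
Thus $|H_i|<b^{L-i}$ for all $i$, and we have a hierarchy of degree $d$.

A piece of level $i$ starts in $H_i\cup\{p\}$ and ends in $T\cup\{t\}$, a set of size at most $3K$.
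Allowing for the at most $K$ toll arcs, we get $n_i\leq4K(|H_i|+1)$.
In particular $n_i\leq12K^2$, and
\[
\sum_{j=1}^Ld^jn_{j-1}\leq\sum_{j=1}^L4Kd^jb^{L-j+1}\leq W .
\]
As long as some link of level less than $L$ has weight below $\theta_{\min}$, or some link of level $L$ has weight below $\theta$, delete all paths that use it.
The weight lost is at most $12LK^2\theta_{\min}+3K\theta\leq D/2$, and Lemma~\ref{lem:route} applies to what remains.
By \eqref{eq:sums}, some remaining link $\lambda$ of level $L$ has $\ell\cdot\phi_\lambda+\omega_\lambda\leq2(K+W)/D$.
It leads from $p$ to a vertex $v\notin S$.
But $\Route_L(p,v,\theta,\ell)$ has cost at most
$8^L\bigl(\frac{K+W}{6K}+d^L\bigr)\leq8^LW/K$, so $v\in S$, a contradiction.
\end{proof}

\section{From many pairs to one flow}\label{sec:pairs}

Treating the pairs one at a time is too expensive, since one edge of an optimal solution may serve $\Omega(n)$ of them.
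We instead measure progress as Frank~\cite{frank} does for connectivity augmentation, by the capacity that would have to be attached to the vertices from outside.

Fix a reservation $z$ and a number $\eta\in[0,R]$.
A set $X$ is \emph{$\eta$-deficient} if $h_z(X)>\eta$.
A vector $a\in\R^V_{\geq0}$ is an \emph{$\eta$-cover} if the \emph{slack}
\[
\sigma(X)=a(X)+\eta-h_z(X)
\]
is nonnegative for all $X\subseteq V$.
Let $\nu_\eta(z)$ be the minimum of $a(V)$ over all $\eta$-covers.
It does not increase when $z$ grows.
By weak supermodularity, all $X$ and $Y$ satisfy at least one of
\begin{align}
\sigma(X)+\sigma(Y)&\geq\sigma(X\cap Y)+\sigma(X\cup Y),\label{eq:sub}\\
\sigma(X)+\sigma(Y)&\geq\sigma(X\setminus Y)+\sigma(Y\setminus X)+2a(X\cap Y).\label{eq:posi}
\end{align}
Minimizing $a(X)+z(\delta(X))$ over the sets that contain some given vertices and avoid others is a minimum cut problem.
By trying all pairs $i,j$ we can therefore minimize $\sigma$, or maximize $h_z$, over such sets in polynomial time.

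The first lemma finds a small set of vertices that can carry a cover.
It is known that minimal deficient sets are subtrees of a tree~\cite{smnf}, and a Gomory-Hu tree~\cite{gh} gives a short proof.
Recall that deleting an edge $xy$ of such a tree leaves the two sides of a minimum $x$-$y$-cut.

\begin{lemma}\label{lem:transversal}
One can find in polynomial time a set $P\subseteq V$ that meets every $\eta$-deficient set, such that there are $|P|$ pairwise disjoint $\eta$-deficient sets.
\end{lemma}
\begin{proof}
Take a Gomory-Hu tree for the capacities $z$, and let $X$ be an inclusionwise minimal $\eta$-deficient set.
We claim that $X$ is connected in the tree.
Let $r(X)=r_{ij}$ with $i\in X$ and $j\notin X$.
Suppose that the tree path from $i$ to some $v\in X$ contains a vertex $y\notin X$.
Let $x$ precede $y$ on this path, and let $C$ be the side of the edge $xy$ that contains $y$.
Then $C\setminus X$ is also an $x$-$y$-cut, so $z(\delta(C\setminus X))\geq z(\delta(C))$, and therefore $z(\delta(X\setminus C))\leq z(\delta(X))$.
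The set $X\setminus C$ contains $i$ but neither $j$ nor $v$.
It is a smaller $\eta$-deficient set, a contradiction.

Root the tree and scan its vertices, children before parents.
Add $v$ to $P$ if the subtree rooted at $v$ contains an $\eta$-deficient set that avoids the current $P$, and let $X_v$ be a minimal such set.
Every minimal $\eta$-deficient set is met once its top vertex has been scanned.
It follows that $v$ is the top vertex of $X_v$.
A later set $X_{v'}$ is connected, avoids $v$, and has its top outside the subtree of $v$, so it is disjoint from $X_v$.
\end{proof}

Call a cover \emph{minimal} if every vertex with $a(v)>0$ lies in a set of slack zero.
Any cover can be made minimal by lowering each coordinate in turn as far as possible.
The next lemma is Frank's~\cite{frank}.

\begin{lemma}\label{lem:minimal}
Every minimal $\eta$-cover $a$ has $a(V)=\nu_\eta(z)$.
\end{lemma}
\begin{proof}
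Cover the support of $a$ by sets of slack zero with the least total cardinality.
If two of them intersect, we can replace them by their union in case \eqref{eq:sub}, and by their differences in case \eqref{eq:posi}.
So the sets are disjoint.
Every $\eta$-cover has at least as much weight as $a$ on each of them.
\end{proof}

To lower $a(p)$ by $\theta$ we must raise the slack of every set containing $p$ to $\theta$.
The main lemma of this section turns that task into a single flow problem.
Let $J=\lfloor\log_2n\rfloor+1$.

\begin{lemma}\label{lem:network}
Let $a$ be an $\eta$-cover, let $p\in V$, and let $0<\theta\leq a(p)/(8J)$.
One can construct in polynomial time a capacitated digraph $N_p$, on $V$ and a new vertex $t$, with $O(m+n^4)$ arcs, such that every $X\subseteq V$ containing $p$ satisfies
\[
N_p(X)\geq\sigma(X),\qquad\text{with equality if }\sigma(X)\leq\theta .
\]
\end{lemma}
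\begin{proof}
All sets in this proof contain $p$.
An ordered pair $\pi=(i_\pi,j_\pi)$, with requirement $r_\pi$, \emph{tags} $X$ if $i_\pi\in X$ and $j_\pi\notin X$.
It does so \emph{with slack} $a(X)+\eta+z(\delta(X))-r_\pi$, which is at least $\sigma(X)$.

\emph{Uncrossing.}
Suppose that $\pi$ tags $X$ and $\psi$ tags $Y$, with slacks that sum to $s<a(p)$.
We claim that each of $X\cap Y$ and $X\cup Y$ is tagged by $\pi$ or $\psi$ with slack at most $s$.
To see this, set all other requirements to zero.
The resulting slack function is still nonnegative and satisfies \eqref{eq:sub} or \eqref{eq:posi}.
The latter is impossible because $p\in X\cap Y$.
So both sets have slack at most $s<a(p)$ in this function, and each must separate the ends of $\pi$ or of $\psi$.
The orientation is the right one, because $j_\pi,j_\psi\notin X\cap Y$ and $i_\pi,i_\psi\in X\cup Y$.

\emph{Two orders.}
Write $\pi\to\psi$ if $\pi$ tags, with slack at most $2\theta$, a set that misses $i_\psi$.
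We claim that this relation is acyclic.
Consider a cycle $\pi_1\to\dots\to\pi_q\to\pi_1$ with $2\leq q\leq n^2$, where the set $X_l$ certifies the arc that leaves $\pi_l$.
Let $l=\lfloor q/2\rfloor+1$.
The set $X_1\cap X_l$ misses the first vertices of both $\pi_2$ and $\pi_{l+1}$, and it is tagged by $\pi_1$ or $\pi_l$.
So it certifies a shortcut from $\pi_1$ to $\pi_{l+1}$ or from $\pi_l$ to $\pi_2$, with slack at most the sum of the two slacks.
Either way we get a cycle of length at most $\lceil q/2\rceil$.
Repeat this with the shortcut as the first arc.
After at most $2J$ steps the cycle has length one, and the slack never exceeds $2\theta(2J+1)<a(p)$.
A cycle of length one is impossible, since a set tagged by $\pi$ contains $i_\pi$.

The same argument with unions applies to the second vertices.
Hence there are linear orders $\leq_1$ and $\leq_2$ on the ordered pairs such that, whenever $\pi$ tags $X$ with slack at most $2\theta$,
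\begin{equation}\label{eq:orders}
i_\psi\in X\ \text{ for all }\psi\leq_1\pi,\qquad j_\psi\notin X\ \text{ for all }\psi\geq_2\pi .
\end{equation}
Both orders can be computed with minimum cuts.

\emph{Auxiliary arcs.}
Let $\rho_1<\rho_2<\dots$ be the distinct positive requirements, and let $\rho_0=0$.
Fix one value $\rho_k$.
Let $\Pi$ be the set of pairs with requirement at least $\rho_k$ that tag some set with slack at most $\theta$.
Say that $\psi$ dominates $\pi$ if $\psi\leq_1\pi$ and $\psi\geq_2\pi$.
The members of $\Pi$ that no other member dominates can be listed as $(i_1,j_1),\dots,(i_q,j_q)$, increasing in both orders.
Create the arcs
\[
(p,i_1),\ (j_1,i_2),\ \dots,\ (j_{q-1},i_q),\ (j_q,t),
\]
each with capacity $\rho_k-\rho_{k-1}$.
If $q=0$, this is the single arc $(p,t)$.
We count how many of these arcs leave a set $X$.

If $r(X)<\rho_k$, then $X$ separates no pair $(i_l,j_l)$, so at least one of the arcs leaves $X$.

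Now assume $\sigma(X)\leq\theta$.
Then $r(X)>0$, so some pair $\pi$ with $r_\pi=r(X)$ tags $X$ with slack at most $\theta$.
If $r(X)\geq\rho_k$, then $\pi\in\Pi$, and $\pi$ is dominated by some $(i_l,j_l)$, possibly itself.
By \eqref{eq:orders}, $X$ contains $i_1,\dots,i_l$ and misses $j_l,\dots,j_q$, so none of the arcs leaves $X$.

If $\sigma(X)\leq\theta$ and $r(X)<\rho_k$, then each listed pair lies inside or outside $X$.
Suppose that $(i_l,j_l)$ lies inside, and let it tag $Y$ with slack at most $\theta$.
It also tags $X\cap Y$.
Since its requirement exceeds $r_\pi$, uncrossing shows that it does so with slack at most $2\theta$.
By \eqref{eq:orders} we get $i_1,\dots,i_l\in X$.
So the pairs inside $X$ form a prefix of the list, and exactly one of the arcs leaves $X$.

Summing over $k$, the auxiliary arcs that leave $X$ have capacity at least $R-r(X)$, with equality if $\sigma(X)\leq\theta$.

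\emph{The network.}
Add two opposite arcs of capacity $z(e)$ for each edge $e$, and an arc $(v,t)$ of capacity $a(v)$ for each $v\in V$.
The capacity leaving $X$ is now at least $\sigma(X)+R-\eta$, with equality if $\sigma(X)\leq\theta$.
In particular there is a feasible $p$-$t$-flow of value $R-\eta$.
Let $N_p$ be its residual network.
\end{proof}

A flow from $p$ need not reach $t$ to be useful.
It is enough that it meets a flow from another vertex.
Say that $p$ and $p'$ \emph{conflict} if some set containing both has slack less than $2\theta$.

\begin{lemma}\label{lem:meet}
Let $a$ be a minimal $\eta$-cover, and let $p$ and $\theta$ be as in Lemma~\ref{lem:network}.
Each of the following actions decreases $\nu_\eta$ by at least $\theta$.
\begin{enumerate}[(a)]\itemsep=-2pt
\item Paying for a feasible $p$-$t$-flow of value $\theta$ in $N_p^+$.
\item Paying for a feasible $p$-$v$-flow in $N_p^+$ and a feasible $p'$-$v$-flow in $N_{p'}^+$, both of value $\theta$, where $v\in V$, and $p'\neq p$ has $a(p')\geq8J\theta$ and does not conflict with $p$. No flow is needed from $v$ to itself.
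\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma'\geq\sigma$ be the slack of $a$ after paying.
By \eqref{eq:pay} and Lemma~\ref{lem:network}, a set that contains the start of a paid flow but not its end has $\sigma'\geq\theta$.
By Lemma~\ref{lem:minimal}, it suffices to show that $a(p)$ or $a(p')$ can be lowered by $\theta$.
This is immediate in case (a).

If it fails in case (b), there are sets $X\ni p$ and $Y\ni p'$ with $\sigma'(X),\sigma'(Y)<\theta$.
Both contain $v$.
Since there is no conflict, we have $p'\notin X$, $p\notin Y$, and $\sigma'(X\cup Y)\geq2\theta$.
The sets $X\setminus Y\ni p$ and $Y\setminus X\ni p'$ miss $v$, so each has $\sigma'\geq\theta$.
Thus $\sigma'$ violates both \eqref{eq:sub} and \eqref{eq:posi}, which is impossible.
\end{proof}

\section{An $O(n^{1/2+\epsilon}\sqrt{\log 2R})$-approximation algorithm}\label{sec:algorithm}

We first solve mixed instances.
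Suppose that we know an integer $1\leq K\leq n^{O(1)}$ such that some feasible reservation $z^*$ has price at most $K$.
Let $T^*$ be the set of ends of its toll edges, so $|T^*|\leq2K$.
Let $M=n^{O(1)}$ bound $K$ and the sizes of the networks $N_p^+$, and take $\Lambda\geq128J^2$ in Lemma~\ref{lem:ball}.

The algorithm works in phases.
A phase starts with $h_z\leq\Delta$ and repeats Algorithm~\ref{alg:step} until $h_z\leq\Delta/2$.
It uses the values
\[
\eta_j=\Bigl(1+\frac jJ\Bigr)\frac\Delta4\quad(0\leq j\leq J),\qquad
\alpha=\frac{\Delta}{16J},\qquad
\theta=\frac{\Delta}{4K\Lambda}\leq\frac{\alpha}{32J}.
\]
Each step picks a threshold $\eta_j$ at which the number of disjoint deficient sets is stable.
There, a minimal cover has many large coordinates with few conflicts among them.
The more such coordinates there are, the sooner two of the sets from Lemma~\ref{lem:ball} must meet in $T^*$.

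\begin{algorithm}[ht]
{\bf Input:} a reservation $z$ with $\Delta/2<\max_Xh_z(X)\leq\Delta$.
\begin{enumerate}[{\bf 1}]\itemsep=-2pt
\item For $0\leq j\leq J$, let $P_j$ be the set from Lemma~\ref{lem:transversal} for $\eta_j$.
\item Choose $j<J$ with $|P_j|\leq2|P_{j+1}|$, and put $\eta=\eta_j$ and $P=P_j$.
\item If $|P|\geq32JK$, raise $z$ on rented edges, at an extra price of at most $K$, so as to minimize $\nu_\eta$, and stop.
\item Start with $a=\Delta$ on $P$ and $a=0$ elsewhere, and lower $a$ to a minimal $\eta$-cover.
\item Let $Q$ be a maximal conflict-free subset of $\{p\mid a(p)\geq\alpha\}$.
\item For each $p\in Q$, apply Lemma~\ref{lem:ball} to $N_p^+$ with $D=\Delta/4$ and $\kappa=\lfloor2K/|Q|\rfloor$, and call the resulting set $S_p$.
\item If $t\in S_p$ for some $p$, pay for its $p$-$t$-flow. Otherwise find $v\in S_p\cap S_{p'}$ with $p\neq p'$, and pay for the flows from $p$ and $p'$ to $v$.
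\end{enumerate}
\caption{One step of a phase.}\label{alg:step}
\end{algorithm}

\begin{lemma}\label{lem:step}
Algorithm~\ref{alg:step} can be carried out in polynomial time.
Before the step, $\Delta/(4J)\leq\nu_\eta(z)\leq n\Delta$.
For some $\xi$ with $1/(128JK^2\Lambda)\leq\xi\leq1/2$, the step multiplies $\nu_\eta$ by at most $1-\xi$ and raises the price by $O(\xi J^2\Lambda^2K^{2+1/L})$.
\end{lemma}
\begin{proof}
All sets $P_j$ are nonempty and $|P_0|\leq n<2^J$, so the index in Line~2 exists.
There are $|P_{j+1}|$ disjoint sets of deficiency more than $\eta+\Delta/(4J)$, and putting $\Delta$ on each vertex of $P$ gives an $\eta$-cover.
Hence
\begin{equation}\label{eq:nu}
\frac{|P|\Delta}{8J}\leq\frac{|P_{j+1}|\Delta}{4J}\leq\nu_\eta(z)\leq|P|\Delta .
\end{equation}

Suppose that $|P|\geq32JK$.
Line~3 is a linear program in the new reservation and a cover, and it can be separated with minimum cuts.
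One candidate raises $z$ to $\max(z,z^*)$ on the rented edges.
After that, no set avoiding $T^*$ has positive deficiency, so $\nu_\eta\leq2K\Delta$.
By \eqref{eq:nu} this is at most half the old value, and the lemma holds with $\xi=1/2$.

Now let $|P|<32JK$, and call $p$ heavy if $a(p)\geq\alpha$.
The other vertices carry at most $|P|\Delta/(16J)$ in total, and $a\leq\Delta$.
So by \eqref{eq:nu} there are at least $|P|/(16J)$ heavy vertices.

A heavy vertex $p$ conflicts with fewer than $16J$ other heavy vertices.
Otherwise, take $16J$ sets that certify such conflicts.
They all contain $p$, and their slacks sum to less than $32J\theta\leq\alpha\leq a(p)$.
When we form their union $U$ one set at a time, \eqref{eq:posi} never applies, so $\sigma(U)<\alpha$.
But $a(U)\geq16J\alpha=\Delta$, which gives $\sigma(U)\geq\eta>\alpha$.
It follows that $|Q|\geq|P|/(256J^2)$.

For $p\in Q$ and $p\in X\subseteq V$, Lemma~\ref{lem:network} and the feasibility of $z^*$ give
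\[
N_p(X)+(\max(z,z^*)-z)(\delta(X))\geq\sigma(X)+h_z(X)\geq\eta\geq\Delta/4 .
\]
So $N_p^+$ has an acyclic feasible $p$-$t$-flow of value $\Delta/4$ that sends at most $z^*(e)$ over the new arcs of each edge $e$.
Its cost is at most $K$, and its toll arcs have their ends in $T^*$.
By Lemma~\ref{lem:ball}, either $t\in S_p$ or $|S_p\cap T^*|\geq\kappa+1$.
Since $|Q|(\kappa+1)>2K\geq|T^*|$, Line~7 succeeds.

By Lemma~\ref{lem:meet}, $\nu_\eta$ drops by at least $\theta$.
In view of \eqref{eq:nu} we may take $\xi=1/(4K\Lambda|P|)$.
The price grows by at most $2\Lambda(\kappa+1)^{1+1/L}$.
Finally, $\kappa+1\leq3K$ and $\kappa+1=O(J^2K/|P|)=O(\xi J^2K^2\Lambda)$.
\end{proof}

\begin{proposition}\label{prop:mixed}
Fix $L$.
Given a mixed instance and $K$ as above, one can find in polynomial time a reservation $z$ with $h_z\leq1/2$ and price $O(K^{2+1/L}(\log n)^{O(L)}\log2R)$.
\end{proposition}
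\begin{proof}
Start with $z=0$ and run $\lceil\log_22R\rceil$ phases, with $\Delta=R,R/2,R/4,\dots$.
After each step, round $z$ up to multiples of $1/m$.
This keeps its encoding short and adds at most $1$ to the price, which the bound of Lemma~\ref{lem:step} absorbs.

Consider the steps of one phase that choose the same index $j$.
The value $\nu_{\eta_j}$ never increases, and before each of these steps it lies between $\Delta/(4J)$ and $n\Delta$.
So their values $\xi$ sum to at most $1+\ln(4Jn)$.
There are $J$ indices, and Lemma~\ref{lem:step} bounds both the number of steps and their total price.
\end{proof}

It remains to choose which edges of a \cnd{} instance are rented.
Renting more of them makes $K$ smaller, but makes the final rounding more expensive.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$ there is a deterministic polynomial time algorithm for \cnd{} with approximation ratio $O(\min\{n,\ n^{1/2+\epsilon}\sqrt{\log2R}\})$.
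\end{theorem}
\begin{proof}
We may assume that the edges of cost zero are not feasible.
By trying polynomially many powers of two we may assume that we know $B$ with $\OPT\leq B\leq2\OPT$.
A run is abandoned if one of its steps fails to make the progress promised by Lemma~\ref{lem:step}, and we return the cheapest solution found.

Delete the edges of cost more than $B$.
For an integer $1\leq k\leq n$ let $\tau=B/k$, and call an edge cheap if $c(e)\leq\tau$ and expensive otherwise.
We form a mixed instance.
A cheap edge is rented at unit price $c(e)/(\tau u(e))$.
An expensive edge becomes a path of $\lceil c(e)/\tau\rceil$ toll edges of capacity $u(e)$, whose inner vertices have no requirements.
This instance has size $n^{O(1)}$, and an optimal solution gives a feasible reservation of price at most $K=2k$.

Apply Proposition~\ref{prop:mixed}, and let $C$ be the price of its output.
Define $z$ on the original graph by keeping the values on cheap edges, and by setting $z(e)=u(e)$ for an expensive edge if its whole path was bought and $z(e)=0$ otherwise.
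Any cut of $G$ extends to the subdivided graph so that only the paths of its own edges are cut, each once and at an unbought edge if there is one.
Hence $z(\delta(X))\geq r(X)-1/2$ for all $X\subseteq V$.
Also $\sum_ec(e)z(e)/u(e)\leq\tau C$.

Now fix $x=z$ on the expensive edges, and let $x$ on the cheap edges be a vertex that minimizes $\sum_ec(e)x(e)/u(e)$ subject to $0\leq x\leq u$ and $x(\delta(X))\geq r(X)-1/2$ for all $X$.
We return the support of $x$.
It is feasible because capacities and requirements are integers.
By Fact~\ref{fact:jain}, fewer than $2n$ edges lie strictly between their bounds, and all of them are cheap.
So the cost is at most
\[
\tau C+2n\tau=O\Bigl(k^{1+1/L}(\log n)^{O(L)}\log2R+\frac nk\Bigr)\cdot\OPT .
\]
If $\log_22R\leq n$, then $k=\lceil\sqrt{n/\log_22R}\,\rceil$ and $L=\lceil1/\epsilon\rceil$ give the ratio $O(n^{1/2+\epsilon}\sqrt{\log2R})$.

For the ratio $O(n)$, which is the smaller one if $\log_22R>n$, take $k=1$.
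Then all edges are cheap and the last linear program can be solved directly.
Its value is at most $\OPT$, so the cost is at most $\OPT+2nB$.
\end{proof}

\section{Variants of \cnd{}}\label{sec:variants}

In \emph{directed Fixed-Charge Flow} the graph is directed, and the goal is a cheapest set of arcs that supports an $s$-$t$-flow of value $R$.
Lemma~\ref{lem:ball} holds in digraphs, and with one pair Section~\ref{sec:pairs} is not needed.

\begin{theorem}\label{thm:flow}
For every fixed $\epsilon>0$ there is an $O(n^{1/2+\epsilon}\sqrt{\log2R})$-approximation algorithm for directed Fixed-Charge Flow.
\end{theorem}
\begin{proof}
Define $B$, $k$, $\tau$, $K$ and the mixed instance as in Theorem~\ref{thm:main}, with arcs in place of edges.
Given a reservation $z$, let $N$ be the residual network of a maximum flow under the capacities $z$, and let $R-D$ be the value of that flow.
Form $N^+$ with one new arc for each arc that is not fully reserved.
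If $D>0$, an optimal solution shows that $N^+$ has a feasible $s$-$t$-flow of value $D$ and cost at most $K$.
Lemma~\ref{lem:ball} with $\kappa=2K$ therefore reaches $t$.
Paying for its flow multiplies $D$ by at most $1-1/(K\Lambda)$, at a price of $O(\Lambda K^{1+1/L})$, which includes rounding $z$ up as before.
After $\lceil K\Lambda\ln2R\rceil$ rounds we have $D\leq1/2$, at a total price of $C=O(\Lambda^2K^{2+1/L}\log2R)$.

Consider the minimum cost flow problem on the bought expensive arcs, which are now free, and the cheap arcs, with unit costs $c(e)/u(e)$.
The value $R-1/2$ can be routed at cost at most $\tau C$.
Since capacities are integers, the value $R$ can be routed too, and the minimum cost is linear on $[R-1,R]$.
So routing $R$ costs at most $2\tau C$.
A basic optimal flow has fewer than $n$ arcs strictly between their bounds, so its support costs at most $3\tau C+n\tau$.
We choose $k$ and $L$ as before.
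If $\log_22R>n$, we take $k=1$ and solve the flow problem directly.
\end{proof}

In \emph{Minimum Shared Edges} one looks for $R$ paths from $s$ to $t$ such that as few arcs as possible lie on more than one path.
Assadi et al.~\cite{assadi} gave an $O(n^{3/4})$-approximation.
To model the problem as Fixed-Charge Flow, replace each arc by a free copy of capacity $1$ and a copy of cost $1$ and capacity $R$.
We may assume $R\leq m+1$, because for every $R>m$ a set of shared arcs suffices exactly when it contains an $s$-$t$-path.

\begin{corollary}
For every fixed $\epsilon>0$ there is an $O(n^{1/2+\epsilon})$-approximation algorithm for Minimum Shared Edges.
\end{corollary}

Two questions remain.
We do not know whether the factor $\sqrt{\log2R}$ can be removed, and the known hardness results do not exclude an exponent below $1/2$.

\end{document}
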